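\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}

\title{\Large\bf Crossing limit cycles of Li\'enard systems and the cyclicity of
nilpotent singularities of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The bifurcation diagrams proposed by Dumortier, Roussarie and Sotomayor for nilpotent
singularities of codimension three of saddle, focus and elliptic type contain at most two limit
cycles. This count was in part conjectural. We prove it for arbitrary smooth perturbations: in a
fixed neighborhood of the singularity there are at most two periodic orbits, counted with
multiplicity, and the bound is attained. The proof rests on two general results. The first is a
criterion for at most two crossing limit cycles of a possibly discontinuous Li\'enard system with
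several equilibria. The second transfers any prescribed number of small periodic orbits of a smooth
system, together with their multipliers, to a Li\'enard system with uniformly controlled coefficients.
\vskip 0.2cm
{\bf Keywords:} cyclicity, degenerate Bogdanov--Takens bifurcation, Li\'enard systems, limit cycles,
nilpotent singularities
\end{abstract}

\section{Introduction and main results}

Many problems on limit cycles in the plane lead to the Li\'enard system
\begin{equation}
\dot x=y,\qquad \dot y=-g(x)-f(x)y.
\label{LS}
\end{equation}
When the damping $f$ changes sign once, uniqueness of limit cycles is well understood. Dumortier and
Rousseau \cite{DR} and Dumortier and Li \cite{DL} obtained criteria for smooth systems, including
cycles around several equilibria. Llibre, Ponce and Torres \cite{LPT} allowed $f$ and $g$ to jump.
Li, Chen and Chen \cite{LCC} allowed both jumps and several equilibria, and applied their criterion to
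piecewise linear systems without sliding. For general piecewise linear systems with one switching
line, the sharp bound three was recently given by Xu and Yu \cite{XY}.

The smooth criteria were developed for a local problem, the unfolding of nilpotent singularities of
codimension three \cite{DRSZ}. Two limit cycles occur in that problem, so uniqueness criteria cannot
settle it. Our goal is to extend the theory for system (\ref{LS}) from one cycle to two, and then to
determine the number of limit cycles in the local problem.

Let $J$ be an open interval containing $0$ and let $J^\pm:=\{x\in J:\pm x>0\}$. We assume that the
restrictions of $f$ and $g$ to $J^\pm$ extend to $C^2$ functions on $J^\pm\cup\{0\}$. They may jump at
$0$. A {\it crossing periodic orbit} is a periodic orbit in $J\times\mathbb R$ that meets the line
$x=0$, and meets it only at points with $y\ne0$. Our basic hypothesis is the following.
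\begin{description}
\item[(H1)] $xf(x)>0$ for $x\ne0$.
\end{description}
Under {\bf(H1)} the function $p=F(x):=\int_0^xf$ has an inverse $x^\pm(p)$ on each of $J^\pm$. As in
\cite{LCC}, define
$$
\varphi^\pm(p):=\frac{g(x^\pm(p))}{f(x^\pm(p))},\qquad K(x):=\frac{g'(x)f(x)-g(x)f'(x)}{f(x)^3},
$$
so that $(\varphi^\pm)'(p)=K(x^\pm(p))$. We use two alternative shape conditions.
\begin{description}
\item[(H2)] $K$ is strictly increasing on each of $J^-$ and $J^+$. Equivalently, $\varphi^+$ is
strictly convex and $\varphi^-$ is strictly concave.
\item[(H3)] There are $p_*>0$ and $\kappa\in\mathbb R$ such that, wherever these functions are defined,
$\varphi^+<\varphi^-$ for $p<p_*$, while $\varphi^+>\varphi^-$ and
$(\varphi^+)'\ge\kappa\ge(\varphi^-)'$ for $p>p_*$.
\end{description}

\begin{thm}
System {\rm(\ref{LS})} with {\bf(H1)} and {\bf(H2)} has at most two crossing periodic orbits. If it has
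two, then both are hyperbolic, the inner one is stable and the outer one is unstable. A nonhyperbolic
crossing periodic orbit has multiplicity two.
\label{two}
\end{thm}

No sign condition is imposed on $g$. The bound counts all crossing periodic orbits together, even
when they surround different sets of equilibria. The idea of fitting half-orbits by a two-parameter
family, and of following the fitted parameters along the orbit, is due to \cite{OA}, where $F$ is
fitted by quadratic functions of the potential $\int g$. Cao, Chen and Tang \cite{CCT} derived from it
a two-cycle criterion under the assumption $xg(x)>0$. With several equilibria the potential is not a
coordinate. We use $F$ as the coordinate instead and fit by linear systems.

\begin{thm}
System {\rm(\ref{LS})} with {\bf(H1)} and {\bf(H3)} has at most one crossing periodic orbit, which is
hyperbolic and unstable if it exists.
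\label{one}
\end{thm}

Theorem~\ref{one} is a variant of \cite[Theorem 1.2]{LCC}, and its scaling argument goes back to
\cite{DR,DL}. We need it without restrictions on the zeros of $g$, and with $\varphi^\pm$ unbounded at
$p=0$.

Near a nilpotent singularity, a smooth vector field and all its small perturbations can be written as
\begin{equation}
\dot x=y,\qquad \dot y=\Phi(x,y),
\label{gen}
\end{equation}
by taking $\dot x$ as the second coordinate. The next theorem connects (\ref{gen}) with (\ref{LS}).

\begin{thm}
Let $\Phi_0$ be $C^\infty$ near the origin and let $N\ge0$, $n\ge2$ be integers. There are $\rho,M>0$
and a $C^\infty$ neighborhood of $\Phi_0$ with the following property. Let $\Phi$ belong to this
neighborhood and let $\Gamma_1,\dots,\Gamma_N$ be periodic orbits of {\rm(\ref{gen})} in
$(-\rho,\rho)^2$. Then a $C^1$ diffeomorphism $(x,y)\mapsto(x,yu(x,y))$, with $u>0$, maps each
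$\Gamma_i$ onto a periodic orbit, with the same multiplier, of the Li\'enard system with coefficients
\begin{equation}
\widetilde g=u_0^2\,g,\qquad \widetilde f=u_0f+3u_1g .
\label{tilde}
\end{equation}
Here $g(x):=-\Phi(x,0)$ and $f(x):=-\Phi_y(x,0)$. The functions $u_0(x)$ and $u_1(x)$ have $C^n$ norm
at most $M$ on $[-\rho,\rho]$, and $u_0(0)=1$, $u_0'(0)=-\frac12\Phi_{yy}(0,0)$.
\label{transfer}
\end{thm}

For analytic germs there are exact Li\'enard normal forms \cite{SZ,Lo}. Theorem~\ref{transfer} is of a
different kind. Its change of variables depends on the chosen orbits and is exact only along them. It
needs no analyticity, and its estimates do not deteriorate when the orbits approach equilibria or
polycycles.

We now come to the application. Consider a $C^\infty$ vector field
\begin{equation}
X_0:\qquad \dot x=y,\qquad \dot y=-g_3x^3-g_4x^4-(f_1x+f_2x^2)y+\gamma y^2+\cdots,
\label{nil}
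\end{equation}
where the dots stand for a function whose Taylor series contains only monomials $x^iy^j$ with
$i+2j\ge5$. Every nilpotent singularity of multiplicity at least three has this form. We assume
\begin{equation}
f_1\ne0,\qquad \Delta:=3f_1g_4-5f_2g_3-\gamma f_1g_3\ne0.
\label{nondeg}
\end{equation}
The nilpotent singularities of codimension three are the cusp, treated in \cite{DRS}, and three cases
of (\ref{nil})--(\ref{nondeg}): the {\it saddle} ($g_3<0$), the {\it focus} ($f_1^2<8g_3$) and the
{\it elliptic} case ($f_1^2>8g_3>0$).

Dumortier, Roussarie and Sotomayor \cite{DRSZ} proposed bifurcation diagrams for these three cases,
and the diagrams are widely used in applications (see, e.g., \cite{BKKT}). They show at most two limit
cycles, but rely on conjectures about the number of cycles. After rescaling, the principal part of an
unfolding is a cubic Li\'enard system with linear damping, for which uniqueness was proved in
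\cite{DR,DL}. That family contains centers, near which the terms of higher order decide. The
corresponding Abelian integrals were studied by \.Zo\l\k adek in \cite{DRSZ}. A bound in a fixed
neighborhood also has to be uniform near all polycycles, including the loops of the elliptic sector.
Huzak obtained the bound two for slow-fast versions of the saddle and elliptic cases \cite{Hu1} and for
the saddle-node $g_3=0$ of codimension four \cite{Hu2}. We know of no earlier proof that covers the
three cases of codimension three for arbitrary unfoldings. Our main result is the following.

\begin{thm}
Let $X_0$ satisfy {\rm(\ref{nil})} and {\rm(\ref{nondeg})}. There are a neighborhood $V$ of the origin
and a $C^\infty$ neighborhood $\mathcal U$ of $X_0$ such that every $X\in\mathcal U$ has at most two
periodic orbits in $V$, counted with multiplicity. If there are two, then they are nested and have
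opposite stabilities. The outer one, and likewise the outer side of a double cycle, is repelling when
$\Delta>0$ and attracting when $\Delta<0$. Vector fields arbitrarily close to $X_0$ have two limit
cycles arbitrarily close to the origin.
\label{main}
\end{thm}

Thus the cyclicity is exactly two in the saddle, focus and elliptic cases, and also in the boundary
cases $f_1^2=8g_3$ and $g_3=0$. The upper bound holds for every smooth unfolding, generic or not, with
any number of parameters. The proof uses no blow-up, no Abelian integrals and no expansions near
polycycles. Theorem~\ref{main} concerns limit cycles only. We do not prove the further assertion of
\cite{DRSZ} that generic unfoldings are topologically equivalent to the standard families.

The paper is organized as follows. Theorems~\ref{two} and \ref{one} are proved in Section 2. In
Section 3 we prove Theorem~\ref{transfer} and then deduce Theorem~\ref{main}.

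\section{Proofs of Theorems~\ref{two} and \ref{one}}

Assume {\bf(H1)}. On each side of $x=0$ we use the variable $p=F(x)$ and the time $s$ given by
$ds=f(x)\,dt$, which runs backwards in $x<0$. Both half systems become
\begin{equation}
\frac{dp}{ds}=y,\qquad \frac{dy}{ds}=-y-\varphi(p),
\label{osc}
\end{equation}
with $\varphi=\varphi^\pm$. We call $\varphi$ a {\it profile}. It is $C^2$ for $p>0$, and it is
integrable at $0$ because $\varphi\,dp=g\,dx$. Near points with $p=0$ and $y\ne0$, dependence on
initial data is read off in the coordinates $(x,y)$, where each half system is $C^2$.

An {\it arch} is an orbit of (\ref{osc}) that goes from $(0,a)$ to $(0,-b)$ through $p>0$, with
$a,b>0$. We call $a,b$ its {\it end speeds} and the elapsed time $\lambda$ its {\it duration}. The
energy $y^2/2+\int_0^p\varphi$ decreases along it. Hence, after a local minimum of $p$ the orbit could
never return to that level. So an arch has a single turning point $p=m$, its {\it height}, and
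$\varphi(m)>0$. It consists of two graphs $y=\alpha(p)$ and $y=-\beta(p)$, which satisfy
\begin{equation}
\Big(\frac{\alpha^2}2\Big)'=-\alpha-\varphi,\qquad \Big(\frac{\beta^2}2\Big)'=\beta-\varphi,\qquad
\lambda=\int_0^m\Big(\frac1\alpha+\frac1\beta\Big)dp.
\label{ab}
\end{equation}
In particular $(\alpha^2-\beta^2)'=-2(\alpha+\beta)$, so $\alpha>\beta$ on $[0,m)$.

Put $E=a^2/2$ and define the {\it half map} by $B(E):=b^2/2$. By Liouville's formula,
\begin{equation}
B'(E)=e^{-\lambda(E)},\qquad B''(E)=-\lambda'(E)e^{-\lambda(E)}.
\label{half}
\end{equation}
The return map on the positive $y$-axis is $B_-^{-1}\circ B_+$, where $B_\pm$ is the half map of
$\varphi^\pm$. It is increasing. So a crossing periodic orbit is a pair of arches, of $\varphi^+$ and
$\varphi^-$, with the same end speeds. Its multiplier is $e^{\lambda_--\lambda_+}$, and any two such
orbits are nested.

\begin{lm}
Consider arches of $\varphi_1$ and $\varphi_2$ with the same end speeds, with heights $m_1,m_2$ and
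durations $\lambda_1,\lambda_2$. Let $m=\min\{m_1,m_2\}$. Suppose that $d:=\varphi_1-\varphi_2$ is not
identically zero on $(0,m)$, and that for some $p_*\in[0,m]$ we have $d\le0$ on $(0,p_*)$ and $d\ge0$
on $(p_*,m)$. Then
\begin{description}
\setlength{\itemsep}{0mm}
\item[{\rm(i)}] $d$ takes both signs on $(0,m)$, and $0<p_*<m_1<m_2$;
\item[{\rm(ii)}] $\lambda_1<\lambda_2$, provided that $\varphi_1'(p)\ge\varphi_2'(\bar p)$ for all
$p\in(p_*,m_1)$ and $\bar p\in(p_*,m_2)$.
\end{description}
\label{comp}
\end{lm}

\begin{proof}
Let $D=(\alpha_1^2-\alpha_2^2)/2$ and $\bar D=(\beta_1^2-\beta_2^2)/2$. Both vanish at $p=0$. By
(\ref{ab}),
\begin{equation}
(wD)'=-wd,\qquad(\bar w\bar D)'=-\bar wd,
\label{lin}
\end{equation}
where
$$
w(p)=\exp\Big(-\int_p^m\frac{2\,dp}{\alpha_1+\alpha_2}\Big),\qquad
\bar w(p)=\exp\Big(\int_p^m\frac{2\,dp}{\beta_1+\beta_2}\Big).
$$
The integrals converge because the durations are finite. The ratio $\sigma=w/\bar w$ is strictly
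increasing and at most $1$. Therefore
$$
0<\int_0^m(\sigma-\sigma(p_*))\,\bar wd\,dp=-D(m)+\sigma(p_*)\bar D(m).
$$
If $m_1\ge m_2$, then $D(m)=\alpha_1(m)^2/2\ge\beta_1(m)^2/2=\bar D(m)\ge0$, a contradiction. So
$m_1<m_2$. If $d$ had one sign, we could exchange the indices and also obtain $m_2<m_1$. This proves
(i).

By (\ref{lin}), $\alpha_1\ge\alpha_2$ and $\beta_1\ge\beta_2$ on $[0,p_*]$. It remains to compare the
times spent above $p_*$. Let $\vartheta=(m_2-p_*)/(m_1-p_*)>1$, and contract the part of the second
arch above $p_*$ by $(p-p_*,y)\mapsto(p-p_*,y)/\vartheta$. The image has the same duration, has height
$m_1$, and is an orbit for the profile
$\widetilde\varphi(p)=\vartheta^{-1}\varphi_2(p_*+\vartheta(p-p_*))$.

Apply (\ref{lin}) to the first arch and this image. Now $D$ and $\bar D$ are positive at $p_*$ and
vanish at $m_1$, and $d=\varphi_1-\widetilde\varphi$ is nondecreasing. So $wD$ and $\bar w\bar D$ first
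increase and then decrease, and hence are nonnegative. Thus the first arch is at least as fast at every
level, and strictly faster just above $p_*$. This proves (ii).
\end{proof}

We next describe how the data of an arch depend on the base level. For $0\le h<m$, the part of the
arch above $p=h$ is an arch of $\varphi(h+\cdot)$. Denote its duration by $\lambda=\lambda(h)$. Let
$q$ be the derivative of this duration with respect to $\alpha(h)^2/2$, for fixed $h$, and put
$$
r:=\frac\alpha\beta>1,\qquad \Theta:=(\alpha^2-\beta^2)\,q .
$$
If $\zeta$ solves $\zeta''+\zeta'+\varphi'(p(s))\zeta=0$ with $\zeta=0$ and $\zeta'=1$ at the start of
this part, then $q=\zeta(\lambda)/(\alpha\beta)$. Hence, for $h>0$,
\begin{equation}
\Theta=(r-r^{-1})\,\zeta(\lambda).
\label{zeta}
\end{equation}
We have $d\lambda/dh=-1/\alpha-1/\beta$. Vary the arch and let $\delta$ denote the variation at a fixed
level. Then $\delta\lambda=q\,\delta(\alpha^2/2)$ and
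$\delta(\beta^2/2)=e^{-\lambda}\delta(\alpha^2/2)$, while (\ref{ab}) gives
$\frac{d}{dh}\delta(\alpha^2/2)=-\alpha^{-1}\delta(\alpha^2/2)$. It follows that
$$
\frac{dq}{dh}=\frac q\alpha+\frac1{\alpha^3}+\frac{e^{-\lambda}}{\beta^3}.
$$
Taking $\lambda$ as the independent variable along the arch and using (\ref{ab}) again, we obtain
\begin{align}
\frac{dr}{d\lambda}&=r-r\Big(\frac1\beta-\frac1\alpha\Big)\varphi(h),\label{dr}\\
\frac{d\Theta}{d\lambda}&=\mathcal F(\Theta,r,\lambda):=\frac{\Theta}{r-1}-(r-1)\big(r^{-2}+re^{-\lambda}\big).
\label{dT}
\end{align}
The essential point is that the profile does not appear in (\ref{dT}).

An arch of a profile $\varphi_0+kp$ will be called a {\it linear arch} of slope $k$.

\begin{lm}
For any $a>b>0$ and $\lambda>0$ there is exactly one linear arch with end speeds $a,b$ and duration
$\lambda$. The ratio $a/b$ of a linear arch is an analytic function $R(k,\lambda)$, and $R_k>0$.
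\label{fit}
\end{lm}

\begin{proof}
Put $\tau=\lambda/2$, $z=\theta^2=(k-\frac14)\lambda^2$, $C=\cos\theta$ and $S=\theta^{-1}\sin\theta$.
The functions $C$, $S$ and
\begin{equation}
n_\pm:=\int_0^1e^{\pm\tau t}\,\frac{\sin(\theta(1-t))}{\theta}\,dt=\frac{e^{\pm\tau}-C\mp\tau S}{z+\tau^2}
\label{npm}
\end{equation}
are entire in $z$. Both $n_\pm$ are positive for $z\le\pi^2$. For $0\le z\le4\pi^2$ the numerator of
$n_+$ is at least $e^\tau-1-\tau>0$. At $z=4\pi^2$ we have $n_-<0$.

The solution starting at $(0,a)$ satisfies $p(\lambda)=\lambda e^{-\tau}(aS-\varphi_0\lambda n_+)$. For
$z<4\pi^2$, the condition $p(\lambda)=0$ therefore determines $\varphi_0$. Reversing time gives
$bS=\varphi_0\lambda n_-$ for $b=-y(\lambda)$. Hence $b=an_-/n_+$, by continuity also when $S=0$.

The function $y(s)$ solves $y''+y'+ky=0$. It has at least two zeros in $[0,\lambda]$ if $z\ge4\pi^2$,
and at most two if $z<4\pi^2$. Consequently a linear arch with given $k$ and $\lambda$ exists exactly
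when $z<4\pi^2$ and $n_->0$. It is unique up to a positive factor, and $R=n_+/n_-$.

Let $p(s)$ be such an arch, depending smoothly on $k$ for fixed $\lambda$, and put
$v(s)=p(\lambda-s)$. Then $v''-v'+kv=-\varphi_0$. The derivative $y_k$ satisfies
$y_k''+y_k'+ky_k=-y$ and $\int_0^\lambda y_k\,ds=0$. Multiplying by $v$ and integrating by parts, we get
$$
ba_k-ab_k=-\int_0^\lambda vp'\,ds=-\int_0^{\lambda/2}(vp'-pv')\,ds=2\int_0^{\lambda/2}(p-v)v'\,ds.
$$
Since $\alpha>\beta$, rising to any level takes less time than falling from it. Hence the turning time
is less than $\lambda/2$, and $p>v$, $v'>0$ on $(0,\lambda/2)$. This gives $R_k>0$.

For fixed $\lambda$, the set of admissible $z$ is open and contains $(-\infty,\pi^2]$. At a finite
endpoint of any of its components we have $n_-=0$, so $R\to+\infty$. Since $R$ increases, there is no
finite left endpoint, and the set is one interval. Finally, (\ref{npm}) shows that $R\to1$ as
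$z\to-\infty$. Thus $R(\cdot,\lambda)$ takes each value in $(1,\infty)$ exactly once.
\end{proof}

By (\ref{zeta}), the value of $\Theta$ on a linear arch is
$$
T(k,\lambda):=(R-R^{-1})\,\lambda e^{-\tau}S .
$$
The upper parts of a linear arch are linear arches with the same slope and with all smaller durations.
So $R$ and $T$ satisfy (\ref{dr}) and (\ref{dT}) for fixed $k$. From (\ref{npm}), $R$ is analytic in
$(\lambda,z)$ near $(0,0)$ and equals $1$ for $\lambda=0$. Hence, locally uniformly in $k$,
\begin{equation}
R=1+\lambda/3+O(\lambda^2),\qquad T_k=O(\lambda^4)\qquad(\lambda\to0).
\label{small}
\end{equation}

\begin{lm}
$T_k<0$ for every linear arch.
\label{sign}
\end{lm}

\begin{proof}
We first show that $\mathcal F_r(T,R,\lambda)<0$. Write $r=R$ and $\varrho=re^{-\tau}$. Then
\begin{equation}
Z:=-re^{\tau}\mathcal F_r=2\tau S\,\frac{r+1}{r-1}+(2r-1)\varrho+\frac{2-r}{r\varrho},
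\label{Z}
\end{equation}
and the relation $n_+=rn_-$ gives
\begin{equation}
(r+1)\tau S=\frac r\varrho-\varrho+(r-1)C.
\label{rel}
\end{equation}
Note that $C\ge-1$ for all real $z$. If $r\ge2$, we substitute (\ref{rel}) into (\ref{Z}) and find
$$
Z=2C+\frac{2r^2-3r-1}{r-1}\,\varrho+\frac{r^2+3r-2}{r(r-1)}\,\frac1\varrho>-2+\varrho+\frac1\varrho\ge0 .
$$
If $r<2$ and $S\ge0$, then $Z>0$ directly from (\ref{Z}).

Finally let $r<2$ and $S<0$. Then $\theta>\pi$, so $|S|<1/\pi$. By (\ref{rel}),
$r/\varrho-\varrho<r-1$, that is, $(1-\varrho)(1+r/\varrho)<0$. Thus $\varrho>1$ and
$\tau<\log r<r-1$. So the first term of (\ref{Z}) exceeds $-6/\pi>-2$. The sum of the other two terms
increases with $\varrho\ge1$, and hence is at least $2(r+r^{-1})-2>2$. Again $Z>0$.

Now fix $k$ and let $\mu(\lambda)>0$ solve $\mu'=-\mu/(R-1)$. By (\ref{small}),
$\mu=O(\lambda^{-3})$ and $\mu T_k\to0$ as $\lambda\to0$. Differentiating (\ref{dT}) with respect to
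$k$ gives $(\mu T_k)_\lambda=\mu\mathcal F_rR_k<0$. Therefore $T_k<0$.
\end{proof}

\begin{lm}
Suppose that an arch of a strictly convex profile and an arch of a strictly concave profile have the
same end speeds and the same duration. Then $\lambda'(E)$ is strictly smaller for the first than for
the second.
\label{curv}
\end{lm}

\begin{proof}
We compare each arch with the linear arch that has the same end speeds and duration. Let $\varphi$ be
strictly convex. For $0<h<m$, let $\widehat\varphi_h$ be the linear profile that Lemma~\ref{fit} assigns
to the part of the arch above $h$, and let $\widehat k$ be its slope. Since
$r=R(\widehat k,\lambda)$ and $R_k>0$, the slope $\widehat k$ is a $C^1$ function of $\lambda$.

The difference $d=\varphi(h+\cdot)-\widehat\varphi_h$ is strictly convex. We claim that $d(0)>0$.
Otherwise Lemma~\ref{comp}(i) applies, and $d$ changes sign at some $p_*$. Beyond $p_*$ we have
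$d'>0$. So Lemma~\ref{comp}(ii) shows that the two durations differ, which is false. The same lemma
shows that $d$ is not monotone on $[0,m-h]$. Hence $\widehat k$ lies between $\varphi'(h)$ and
$\varphi'(m)$, and it stays bounded as $\lambda\to0$.

Subtracting equation (\ref{dr}) for the linear arch from (\ref{dr}) for the given arch, we obtain
$$
R_k\,\frac{d\widehat k}{d\lambda}=-r\Big(\frac1\beta-\frac1\alpha\Big)d(0)<0 .
$$
Put $W(\lambda)=\Theta-T(\widehat k,\lambda)$, and let $\mu>0$ solve $\mu'=-\mu/(r-1)$. By (\ref{dT})
and Lemma~\ref{sign},
$$
\frac{d}{d\lambda}(\mu W)=-\mu\,T_k\,\frac{d\widehat k}{d\lambda}<0 .
$$
As $\lambda\to0$, we have $r=1+\lambda/3+O(\lambda^2)$, so $\mu=O(\lambda^{-3})$. For both arches,
$\zeta(\lambda)=\lambda-\lambda^2/2+O(\lambda^3)$, so (\ref{zeta}) gives $W=O(\lambda^4)$. Hence $\mu W$
decreases strictly from $0$.

As $h\to0$, the quantities $\alpha,\beta,\lambda,q$ tend to their values on $p=0$, and $\mu$ has a
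positive limit. Therefore $\Theta<T$ for the whole arch. For a strictly concave profile we exchange the
two profiles in Lemma~\ref{comp}. This gives $d(0)<0$, and then $\Theta>T$. The two given arches have
the same $T$ and the same $a^2-b^2$, so the lemma follows.
\end{proof}

When there are several equilibria, a half map need not be defined on an interval. The next lemma
fills the gaps.

\begin{lm}
Let a profile have arches at $E_1<E_2$, with heights $m_1<m_2$. For $E\in I:=[E_1,E_2]$, set
$\lambda(E)=\infty$ if the orbit of $(0,\sqrt{2E})$ is not an arch. Then $e^{-\lambda}$ is continuous on
$I$, and
$$
B(E)=B(E_1)+\int_{E_1}^Ee^{-\lambda}
$$
defines a $C^1$ extension of the half map to $I$. If $\varphi>0$ on $[m_1,m_2]$, then $\lambda<\infty$
on $I$.
\label{gap}
\end{lm}

\begin{proof}
Let $\Omega$ be the compact region between the two arches. Orbits enter it only through its upper
segment on $p=0$, and leave it only through its lower segment. Both segments are transversal. An orbit
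that enters and is not an arch stays in $\Omega$ for all later $s$. The continuity of $e^{-\lambda}$
then follows from continuous dependence on initial data.

Consider the points of the lower segment whose backward orbits never leave $\Omega$. If they had
positive measure, their backward orbits would fill a set of positive area that stays in $\Omega$ under
the backward flow. This is impossible, since the backward flow of (\ref{osc}) expands area
exponentially. So the image of the increasing map $B$ has full measure in $[B(E_1),B(E_2)]$, and the
formula follows from (\ref{half}).

If $\varphi>0$ on $[m_1,m_2]$, then the simply connected region $\Omega$ contains no equilibrium. By
the Poincar\'e--Bendixson theorem every orbit leaves it.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{two}}]
At a nonhyperbolic crossing periodic orbit, (\ref{half}) and Lemma~\ref{curv} give $(B_+-B_-)''>0$. So
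the orbit has multiplicity two.

Now take any two crossing periodic orbits, at $E_1<E_2$, and extend $B_+$ to $I=[E_1,E_2]$ by
Lemma~\ref{gap}. We shall prove that
\begin{equation}
B_+<B_-\qquad\text{on }(E_1,E_2).
\label{between}
\end{equation}
For $c\ge0$, let $B_c$ be the half map of the strictly concave profile $\varphi^-+c$.

{\bf Step 1}. {\it $B_c$ is defined on all of $I$, and $B_c>B_0=B_-$ for $c>0$.}

By concavity, $\varphi^-$ is positive between the heights of its two arches. So Lemma~\ref{gap} gives an
arch of $\varphi^-$ for every $E\in I$. Fix one, with data $\alpha,\beta,m$, and follow the orbit of
$\varphi^-+c$, $c>0$, from the same starting point. Denote its speeds by $\alpha_c$ and $\beta_c$. By
(\ref{ab}), $\alpha_c<\alpha$ for $p>0$, so it stays below the level $m$.

The energy $y^2/2+\int_0^p(\varphi^-+c)$ decreases by $|y|\,|dp|$. As long as the new orbit has been no
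faster than the old arch at corresponding levels, it has lost less than
$\int_0^m(\alpha+\beta)\,dp=E-B_0(E)$. Its energy then exceeds $B_0(E)>0$. If its speed tends to zero at
a level $p$ during this phase, then $\int_0^p(\varphi^-+c)>0$. So $\varphi^-+c$ is positive somewhere in
$(0,p)$. It is also positive at $m$, and hence at $p$ by concavity. Thus the orbit turns once and cannot
stop on its way down.

If $\beta_c\le\beta$ all the way to $p=0$, the energy estimate gives $B_c(E)>B_0(E)$. Otherwise
$\beta_c=\beta$ at some positive level, and (\ref{ab}) gives $\beta_c>\beta$ at all lower levels. This
proves Step 1.

{\bf Step 2}. {\it Proof of {\rm(\ref{between})}.}

As $c\to\infty$, the heights of these arches tend to $0$ uniformly on $I$, and their speeds remain
bounded. Hence $B_c(E)\to E$ uniformly. On the other hand, $B_+(E)<E$ on $I$. So there is a largest
$c\ge0$ such that $B_+\ge B_c$ somewhere on $I$. For this $c$, continuity gives $B_+\le B_c$ on $I$.

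Suppose that equality holds at an interior point. There $B_+'=B_c'>0$. So both values come from arches,
and these have the same end speeds and duration. Lemma~\ref{curv} gives $(B_+-B_c)''>0$, which is
impossible at a maximum. Thus equality holds only at an endpoint of $I$. By Step 1 this forces $c=0$,
and (\ref{between}) follows.

By (\ref{between}), no crossing periodic orbit lies between two others, so there are at most two. If
there are two, neither is nonhyperbolic, because $(B_+-B_-)''>0$ at an endpoint where $B_+'=B_-'$ would
contradict (\ref{between}). Hence $B_+'<B_-'$ at $E_1$ and $B_+'>B_-'$ at $E_2$. These are the stated
stabilities.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{one}}]
By Lemma~\ref{comp}, the two arches of a crossing periodic orbit satisfy $p_*<m_+<m_-$ and
$\lambda_+<\lambda_-$. So the orbit is hyperbolic and unstable.

Suppose that there are two such orbits, at $E_1<E_2$. We claim that $\varphi^+>0$ between the heights of
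their right arches. If $\kappa\ge0$, this holds because $\varphi^+$ is nondecreasing beyond $p_*$ and is
positive at the smaller height. If $\kappa<0$, then $\varphi^-$ is decreasing beyond $p_*$ and is
positive at the height of the outer left arch. So $\varphi^+>\varphi^->0$ on the interval in question.

By Lemma~\ref{gap}, $B_+-B_-$ extends to a $C^1$ function on $[E_1,E_2]$, and $\lambda_+<\infty$ there.
At each zero of this function, either $\lambda_-=\infty$ or there is a crossing periodic orbit. In both
cases its derivative $e^{-\lambda_+}-e^{-\lambda_-}$ is positive. Such a function has at most one zero,
a contradiction.
\end{proof}

\section{Application to nilpotent singularities}

We first reduce system (\ref{gen}) to Li\'enard form along finitely many orbits. The method is to solve
the conjugacy equation only at moving interpolation nodes.

\begin{proof}[{\bf Proof of Theorem~\ref{transfer}}]
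Let the functions $\Phi$ be defined on $[-\rho_0,\rho_0]^2$, with $\rho_0\le1$. A periodic orbit of
(\ref{gen}) meets $y=0$ at exactly two points. To see this, start at its leftmost point $x_1$ and let
$x_2,x_3$ be the next two crossings. If $x_3>x_1$, then all later crossings lie in $(x_3,x_2)$, because
the orbit cannot cross itself, and the orbit does not close. So $\Gamma_i$ consists of two graphs
$y=a_i(x)$ and $y=-b_i(x)$. Extend $a_i$ and $b_i$ continuously by zero.

For each $x$, take the following $L=2n+4N$ nodes: the point $0$, repeated $2n$ times, and each of the
points $a_i(x)$ and $-b_i(x)$, repeated twice. For a smooth function $\psi(y)$, let $\mathcal I_x\psi$ be
its Hermite interpolation polynomial of degree less than $L$ at these nodes. By Newton's formula and the
integral representation of divided differences, the coefficients of $\mathcal I_x\psi$ are continuous
in $x$. They are bounded by a constant times $\|\psi\|_{C^{L-1}}$, and the constant does not depend on
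the nodes.

We look for $u(x,y)=\sum_{j<L}u_j(x)y^j$, with coefficients in the set
\begin{equation}
|u_0-1|+\sum_{j\ge1}(j+1)|u_j|\le\frac12 .
\label{ball}
\end{equation}
Put $w=yu$. Then $u\ge\frac12$ and $w_y\ge\frac12$ for $|y|\le\rho_0$. Define $\widetilde f$ and
$\widetilde g$ by (\ref{tilde}), and let
$$
\mathcal N:=\frac1{y^2}\Big(w_y\Phi+\frac{\widetilde g}{u}+\widetilde fy\Big).
$$
The formulas (\ref{tilde}) say precisely that the expression in parentheses vanishes to second order at
$y=0$. So $\mathcal N$ is a smooth function of $x,y,u_0,\dots,u_{L-1}$. We solve
\begin{equation}
u_x=-\mathcal I_x\mathcal N,\qquad u(0,y)\equiv1 .
\label{ode}
\end{equation}
This is a system of ordinary differential equations for $u_0,\dots,u_{L-1}$. Its right-hand side is
continuous in $x$ and smooth in the unknowns. On the set (\ref{ball}) it is bounded in terms of finitely
many derivatives of $\Phi$. Hence it has a $C^1$ solution, with uniformly bounded derivative, on an
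interval $[-\rho,\rho]$ that depends neither on the nodes nor on $\Phi$ near $\Phi_0$. We take
$\rho\le\rho_0$. At $x=0$, equation (\ref{ode}) gives $u_0'(0)=-\frac12\Phi_{yy}(0,0)$.

The repeated node $0$ provides more regularity for the first coefficients. For $j<2n$, the coefficient
of $y^j$ in $\mathcal I_x\mathcal N$ is the $j$th Taylor coefficient of $\mathcal N$ at $y=0$. It does
not involve the other nodes, and it is a smooth function of $x,u_0,\dots,u_{j+2}$. By induction on
$i=1,\dots,n$, the functions $u_j$ with $j\le2n-2i+1$ are uniformly bounded in $C^{i+1}$. In particular
$u_0$ and $u_1$ are uniformly bounded in $C^n$.

The map $(x,y)\mapsto(x,w)$ is a $C^1$ diffeomorphism. In the time $\widetilde t$ given by
$d\widetilde t=dt/u$, system (\ref{gen}) becomes $dx/d\widetilde t=w$ and
\begin{equation}
\frac{dw}{d\widetilde t}=ww_x+uw_y\Phi=-\widetilde g-\widetilde fw+uy^2(\mathcal N-\mathcal I_x\mathcal N).
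\label{push}
\end{equation}
The last term and its $y$-derivative vanish on every $\Gamma_i$. So the image of $\Gamma_i$ is a periodic
orbit of the Li\'enard system.

To compare multipliers, put $\chi=uw_y>0$, so that $ww_y=y\chi$. Differentiating the second equality of
(\ref{push}) with respect to $y$, we obtain on $\Gamma_i$
$$
y\chi_x+\Phi\chi_y+\chi\Phi_y=-\widetilde fw_y,\qquad\text{that is,}\qquad
\frac{d}{dt}\log\chi+\Phi_y=-\frac{\widetilde f}{u}.
$$
Hence $\oint\Phi_y\,dt=-\oint\widetilde f\,d\widetilde t$, and the multipliers agree.
\end{proof}

Call a set of periodic orbits {\it admissible} if it has at most one element, or if it consists of two
nested hyperbolic orbits of which the inner is stable and the outer is unstable.

\begin{lm}
For any $\varepsilon,M>0$ there is $\rho>0$ with the following property. Let $f(x)=x$, and let $g$ be
$C^5$ on $(-\rho,\rho)$, with Taylor coefficients $b_j$ at $0$. Assume that $b_4\ge\varepsilon$ and
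$|g^{(5)}|\le M$. Then the set of all periodic orbits of {\rm(\ref{LS})} in $|x|<\rho$ is admissible.
\label{local}
\end{lm}

\begin{proof}
Every periodic orbit satisfies $\oint xy^2\,dt=0$, so it is a crossing periodic orbit. Put
$\xi=\sqrt{2p}$. Then $\varphi^\pm(p)=g(\pm\xi)/(\pm\xi)$ and $d/dp=\xi^{-1}d/d\xi$. Taylor's formula
gives
\begin{align}
\frac{\varphi^+-\varphi^-}{2\xi}&=b_0\xi^{-2}+b_2+b_4\xi^2+O(\xi^3),\label{e0}\\
(\varphi^\pm)'&=2b_3\pm\big(-b_0\xi^{-3}+b_2\xi^{-1}+3b_4\xi\big)+O(\xi^2),\label{e1}\\
(\varphi^\pm)''&=\pm\big(3b_0\xi^{-5}-b_2\xi^{-3}+3b_4\xi^{-1}\big)+O(1).\label{e2}
\end{align}
The remainder in (\ref{e0}) has $\xi$-derivative $O(\xi^2)$, and all constants depend only on $M$. We
take $\rho$ to be a sufficiently small multiple of $\varepsilon/M$. There are three cases.

If $b_0\ge0$ and $b_2\le0$, then (\ref{e2}) gives {\bf(H2)}, and Theorem~\ref{two} applies.

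If $b_0\ge0$ and $b_2>0$, then $\varphi^+>\varphi^-$ by (\ref{e0}). By Lemma~\ref{comp}(i) there is no
periodic orbit.

If $b_0<0$, then the function (\ref{e0}) is strictly increasing in $\xi$ and tends to $-\infty$ as
$\xi\to0$. If it has no zero, there is again no periodic orbit. Otherwise let $p_*$ correspond to its
zero. For $p>p_*$ we have $b_2\ge-b_0\xi^{-2}-b_4\xi^2+O(\xi^3)$. Substituting into (\ref{e1}) gives
$$
\pm\big((\varphi^\pm)'-2b_3\big)\ge-2b_0\xi^{-3}+2b_4\xi+O(\xi^2)>0 .
$$
So {\bf(H3)} holds with $\kappa=2b_3$, and Theorem~\ref{one} applies.
\end{proof}

The lemma places no restriction on $b_0,\dots,b_3$. This is why one argument covers the saddle, focus
and elliptic cases.

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
The change $(y,t)\mapsto(-y,-t)$ reverses the signs of $f_1$ and $\Delta$ and exchanges the
stabilities. The change $(x,y)\mapsto(-x,-y)$ reverses the sign of $f_1$ and preserves $\Delta$. So we
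may assume that $f_1>0$ and $\Delta>0$.

{\bf Step 1}. {\it For $X$ near $X_0$, the set of periodic orbits near the origin is admissible.}

Otherwise there is a sequence $X_\nu\to X_0$ in $C^\infty$ such that each $X_\nu$ has an inadmissible
set of two or three periodic orbits, and these orbits shrink to the origin. Taking the first component
of $X_\nu$ as the second coordinate, we may write $X_\nu$ in the form (\ref{gen}). Here
$\Phi_\nu\to\Phi_0$, the second component of (\ref{nil}).

Apply Theorem~\ref{transfer} with $N=3$ and $n=8$, listing one orbit twice if necessary. We obtain
Li\'enard systems with coefficients $\widetilde f_\nu,\widetilde g_\nu$. Each has an inadmissible set of
periodic orbits, and these shrink to the origin. Along a subsequence the coefficients converge in $C^7$
on a fixed interval. By (\ref{tilde}), and since $u_0(0)=1$ and $u_0'(0)\to-\gamma$, the limits are
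$$
\widetilde f=f_1x+(f_2-\gamma f_1)x^2+O(x^3),\qquad
\widetilde g=g_3x^3+(g_4-2\gamma g_3)x^4+O(x^5).
$$
On a fixed smaller interval, $\widetilde f_\nu$ has a single zero $x_\nu$. It is simple, and
$x_\nu\to0$. Introduce the coordinate
\begin{equation}
\xi={\rm sgn}(x-x_\nu)\Big(2\int_{x_\nu}^x\widetilde f_\nu\Big)^{1/2}
\label{morse}
\end{equation}
and divide the vector field by $d\xi/dx$. This gives a Li\'enard system with damping $\xi$ and restoring
force $\widehat g_\nu=\widetilde g_\nu\,dx/d\xi$. The coordinate changes converge in $C^6$, so the
functions $\widehat g_\nu$ converge in $C^5$ on a fixed interval.

In the limit, $\xi=\sqrt{f_1}\,x\big(1+\frac{f_2-\gamma f_1}{3f_1}x+O(x^2)\big)$. Substituting into
$\int\widetilde g\,dx$, we find that the coefficient of $\xi^4$ in $\lim\widehat g_\nu$ is
\begin{equation}
b_4=\frac{3f_1(g_4-2\gamma g_3)-5g_3(f_2-\gamma f_1)}{3f_1^{7/2}}=\frac{\Delta}{3f_1^{7/2}}>0 .
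\label{b4}
\end{equation}
Thus Lemma~\ref{local} applies for all large $\nu$, with $\rho$ independent of $\nu$. This is a
contradiction. So Step 1 holds for some open neighborhoods $\mathcal U$ and $V$.

{\bf Step 2}. {\it Multiplicities.}

Let $X\in\mathcal U$ have a nonhyperbolic periodic orbit in $V$. By Step 1 it is the only periodic orbit
in $V$. Every small perturbation of its return map, supported near the fixed point, is realized by a
small perturbation of $X$ in a flow box. If the second derivative of the return map vanished, we could
produce three periodic orbits in this way. If the orbit were double and attracting from outside, we
could produce two, with the outer one stable. Both contradict Step 1, because $\mathcal U$ is open. So
the orbit is double and repelling from outside.

{\bf Step 3}. {\it The bound is attained.}

Take $\Phi=\Phi_0-\varepsilon x-\delta x^2$, and carry out the construction in the proof of
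Theorem~\ref{transfer} with $N=0$ and $n=8$. All nodes are now $0$. So $u$ is smooth in
$(x,y,\varepsilon,\delta)$, and the last term of (\ref{push}) is $O(y^{18})$. It does not affect the
first two focal values.

In the coordinate (\ref{morse}), the Li\'enard part has damping $\xi$ and restoring force
$b_1\xi+b_2\xi^2+\cdots$, where $b_1=\varepsilon/f_1$. For $\varepsilon=0$ we have
$b_2=\delta f_1^{-3/2}$. So for each small $\varepsilon>0$ there is a small $\delta$ with $b_2=0$, and
$b_4\ne0$ by (\ref{b4}). Take the coordinate $\eta$ in which the potential equals $\eta^2/2$. Then the
odd part of $F=\xi^2/2$, as a function of $\eta$, begins with a nonzero multiple of $\eta^5$. Hence the
origin is a weak focus of order two (see \cite{CL}). Arbitrarily small perturbations of such a focus
have two limit cycles arbitrarily close to it \cite{ALGM}. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

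\bibitem{ALGM} A. A. Andronov, E. A. Leontovich, I. I. Gordon and A. G. Maier, {\it Theory of
Bifurcations of Dynamic Systems on a Plane}, Wiley, New York, 1973.

\bibitem{BKKT} S. M. Baer, B. W. Kooi, Yu. A. Kuznetsov and H. R. Thieme, Multiparametric bifurcation
analysis of a basic two-stage population model, {\it SIAM J. Appl. Math.} {\bf 66} (2006), 1339--1365.

\bibitem{CCT} C. Cao, H. Chen and Y. Tang, New criteria for upper bounds on the number of limit cycles
in Li\'enard systems, arXiv:2610.30417.

\bibitem{CL} C. Christopher and S. Lynch, Small-amplitude limit cycle bifurcations for Li\'enard systems
with quadratic or cubic damping or restoring forces, {\it Nonlinearity} {\bf 12} (1999), 1099--1112.

\bibitem{DL} F. Dumortier and C. Li, On the uniqueness of limit cycles surrounding one or more
singularities for Li\'enard equations, {\it Nonlinearity} {\bf 9} (1996), 1489--1500.

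\bibitem{DRS} F. Dumortier, R. Roussarie and J. Sotomayor, Generic 3-parameter families of vector fields
on the plane, unfolding a singularity with nilpotent linear part. The cusp case of codimension 3,
{\it Ergodic Theory Dynam. Systems} {\bf 7} (1987), 375--413.

\bibitem{DRSZ} F. Dumortier, R. Roussarie, J. Sotomayor and H. \.Zo\l\k adek, {\it Bifurcations of Planar
Vector Fields: Nilpotent Singularities and Abelian Integrals}, Lecture Notes in Math. 1480, Springer,
Berlin, 1991.

\bibitem{DR} F. Dumortier and C. Rousseau, Cubic Li\'enard equations with linear damping,
{\it Nonlinearity} {\bf 3} (1990), 1015--1039.

\bibitem{Hu1} R. Huzak, Cyclicity of the origin in slow-fast codimension 3 saddle and elliptic
bifurcations, {\it Discrete Contin. Dyn. Syst.} {\bf 36} (2016), 171--215.

\bibitem{Hu2} R. Huzak, Regular and slow-fast codimension 4 saddle-node bifurcations,
{\it J. Differential Equations} {\bf 262} (2017), 1119--1154.

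\bibitem{LCC} T. Li, H. Chen and X. Chen, Crossing limit cycles of nonsmooth Li\'enard systems and
applications, arXiv:1910.07964.

\bibitem{LPT} J. Llibre, E. Ponce and F. Torres, On the existence and uniqueness of limit cycles in
Li\'enard differential equations allowing discontinuities, {\it Nonlinearity} {\bf 21} (2008),
2121--2142.

\bibitem{Lo} F. Loray, A preparation theorem for codimension-one foliations, {\it Ann. of Math.}
{\bf 163} (2006), 709--722.

\bibitem{OA} OpenAI, Two limit cycles for quintic Li\'enard systems, preprint, 2026,
github.com/openai/math.

\bibitem{SZ} E. Str\'o\.zyna and H. \.Zo\l\k adek, The analytic and formal normal form for the nilpotent
singularity, {\it J. Differential Equations} {\bf 179} (2002), 479--537.

\bibitem{XY} Z. Xu and J. Yu, A sharp bound of crossing limit cycle for planar piecewise linear systems
with a straight switching line, arXiv:2610.39490.

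\end{thebibliography}

\end{document}
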